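\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}
\numberwithin{equation}{section}

\newcommand\Sp{\operatorname{Sp}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\rk{\operatorname{rk}}
\newcommand\pf{\operatorname{pf}}
\newcommand\out{\mathrm{out}}
\newcommand\ma{\mathcal{A}}
\newcommand\mb{\mathcal{B}}
\newcommand\me{\mathcal{E}}
\newcommand\mf{\mathcal{F}}
\newcommand\mg{\mathcal{G}}
\newcommand\mk{\mathcal{K}}
\newcommand\ml{\mathcal{L}}
\newcommand\mm{\mathcal{M}}
\newcommand\mn{\mathcal{N}}
\newcommand\mo{\mathcal{O}}
\newcommand\PP{\mathcal{P}}
\newcommand\mr{\mathcal{R}}
\newcommand\mt{\mathcal{T}}
\newcommand\mv{\mathcal{V}}
\newcommand\spin{\mathbb{S}}
\newcommand\DP{\mathsf{D}}

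\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Symplectic strange duality in all characteristics]{Pfaffians, Quot schemes and the symplectic strange duality in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symplectic strange duality is known for smooth complex curves by the work of Abe and Belkale. It is proved here over every algebraically closed field, characteristic two included, for all nodal curves, and in the parabolic form conjectured by Abe. For smooth curves the proof also gives the vanishing of higher cohomology and the Verlinde formula for the symplectic groups in every characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a connected projective curve with at worst nodes over an algebraically closed field $k$ of any characteristic. Let $g\geq 0$ be its genus, $K_X$ its dualizing sheaf, and $D$ a finite set of smooth points, possibly empty. Choose line bundles $L$ and $L'$ with
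$$L\otimes L'=K_X(D),$$
and trivializations of their fibers along $D$ whose product is the residue.

Fix $m,n\geq 1$ and put $G=\Sp(2n)$, $G'=\Sp(2m)$. Let $\mm$ be the moduli stack of vector bundles $E$ of rank $2n$ with a non-degenerate alternating form $\omega:\Lambda^2E\to L$. Let $\mm'$ be the analogous stack of bundles $F$ of rank $2m$ with a form valued in $L'$. On either stack, $\ml$ denotes the inverse of the determinant of cohomology of the tautological bundle.

For a partition $\lambda$ with $m\geq\lambda_1\geq\dots\geq\lambda_n\geq0$, let $\nabla_\lambda$ be the induced (Borel--Weil) module of $G$ with highest weight $\lambda$. If $\lambda^t$ is the transposed partition, then
$$\lambda^*=(n-\lambda^t_m,\dots,n-\lambda^t_1)$$
is a dominant weight of $G'$. Attach such a partition to each point of $D$. We obtain associated vector bundles $\nabla_{\vec\lambda}$ on $\mm$ and $\nabla_{\vec\lambda^*}$ on $\mm'$. They are direct images of line bundles on the stacks of parabolic bundles.

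The bundle $E\otimes F$ carries a quadratic form with values in $K_X(D)$. Its pfaffian (see Sections~\ref{reform} and~\ref{application}) defines a map, unique up to scalars,
\begin{equation}\label{SD}
H^0(\mm',\ml^n\otimes\nabla_{\vec\lambda^*})^*\to H^0(\mm,\ml^m\otimes\nabla_{\vec\lambda}).
\end{equation}

\begin{theorem}\label{main}
The map \eqref{SD} is an isomorphism, for every nodal curve, all weights, and in every characteristic.
\end{theorem}

\begin{theorem}\label{verlinde}
If $X$ is smooth, then $H^i(\mm,\ml^m\otimes\nabla_{\vec\lambda})=0$ for $i>0$, and $H^0(\mm,\ml^m\otimes\nabla_{\vec\lambda})$ has the same dimension as in characteristic zero.
\end{theorem}

In particular, for $D=\emptyset$ and $L=\mo_X$, the Verlinde formula
$$h^0(\mm,\ml^m)=\sum_{\substack{J\subset\{1,\dots,m+n\}\\ |J|=n}}\ \prod_{\substack{i\in J\\ j\notin J}}\Big|2\cos\frac{\pi i}{m+n+1}-2\cos\frac{\pi j}{m+n+1}\Big|^{g-1}$$
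holds for every smooth curve in every characteristic.

For smooth complex curves, $D=\emptyset$ and $L=\mo_X$, Theorem~\ref{main} was conjectured by Beauville~\cite{bea}. Abe~\cite{a1,a2} introduced the parabolic version and proved it for generic curves. Belkale~\cite{bel} showed that the pfaffian sections of theta characteristics are projectively flat for Hitchin's connection, and deduced Beauville's conjecture for all smooth complex curves of genus $\geq2$. He pointed out that the parabolic conjecture remained open for arbitrary curves. The corresponding duality of tensor categories is due to Ostrik, Rowell and Sun~\cite{ors}. In characteristic zero, the vanishing in Theorem~\ref{verlinde} is due to Teleman~\cite{te}.

Belkale's passage from generic curves to all curves is not available in characteristic $p$. A connection has been constructed only under restrictions (see~\cite{bbmp} for the special linear group), and a horizontal map need not have constant rank. Our proof works on a fixed curve. It uses no connection and no dimension formula, so it is also a new proof over $\mathbb{C}$. It rests on three observations.
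\begin{enumerate}
\item A cohomology class on $\mm$ extends to the stack of bundles with an arbitrary alternating form, after multiplication by a power of the pfaffian of that form.
\item On a Quot scheme of sequences $0\to S\to W\to Q\to0$ with $\rk S=2n$, $\rk Q=m$ and $W$ very positive, a general point is the zero scheme of a regular section of a vector bundle. Evaluation at that point is therefore given by Serre duality.
\item The Koszul class of that point factors through the pfaffian of $E\otimes F$, where $F$ runs over the symplectic bundles with Lagrangian quotient $Q$. The numerical constant in this factorization is $\pm1$.
\end{enumerate}
Together these express any theta function on $\mm$ as a linear combination of pfaffians. So \eqref{SD} is surjective, and by symmetry it is injective.

The use of subsheaves of a bundle whose rank is the sum of rank and level comes from the proofs of strange duality for vector bundles by Belkale~\cite{b1} and Marian--Oprea~\cite{mo}. They cut the Quot scheme down to a finite set, whereas we let its dimension grow. The second observation is modeled on the resolutions of the diagonal of Beilinson and Kapranov~\cite{ka}.

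\section{Reformulation in terms of pfaffian sections}\label{reform}

Except in Sections~\ref{pfaff} and~\ref{nodal}, $X$ is smooth. We fix a point $x\notin D$. The stack $\mm$ is smooth and connected, of dimension $(g-1)n(2n+1)$. We will use the following facts, which hold in every characteristic (\cite{fa}, and Section 4.2 of~\cite{bh}):
\begin{itemize}
\item $H^0(\mm,\mo)=k$.
\item For connected $T$, every line bundle on $\mm\times T$ is an exterior product.
\end{itemize}
(For $\deg L$ even, $\mm$ is the stack of $G$-bundles. The odd case follows, because a Hecke transformation identifies the bundles of Lagrangian subspaces of $E_x$ over the stacks for $L$ and $L(-x)$.) Since $\det E_y$ is trivial on $\mm$ for each $y\in X$, we have
\begin{equation}\label{dev}
\det R\Gamma(E\otimes Q)^{-1}\cong\ml^{\rk Q}
\end{equation}
for every class $Q$ in the Grothendieck group of $X$.

Lemma~\ref{extend} will show that $\mm$ has quasi-compact open substacks whose complements have arbitrarily large codimension. So the K\"unneth formula holds for sections on $\mm\times\mm'$.

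\subsection{The pfaffian}\label{pfaff}
We recall the construction of~\cite{mu,ls} in the language of Clifford modules (Section 4.2 of~\cite{bd}). In this form it works over any base. If $X$ is nodal, $x$ stands for a set of smooth points outside $D$, one on each component.

The tensor product of two symplectic spaces has a unique quadratic form which vanishes on decomposable tensors and whose polar form is the product of the two alternating forms. Let $\spin$ be the spinor module of $k^{2n}\otimes k^{2m}$. It is a representation of the simply connected group $G\times G'$. For $(E,F)\in\mm\times\mm'$ put $V=E\otimes F$, and let $\spin_D$ be the graded tensor product of the associated Clifford modules of the fibers $V_p$, $p\in D$.

Let $O$ be the completed local ring at $x$ and $K$ its ring of fractions. The sum of the residues is a quadratic form on $V(K)\oplus V|_D$. The subspace $V_{\out}=H^0(X-x,V)$ is maximal isotropic, by the residue theorem and Serre duality. Let $\mathbb{F}$ be the Clifford module of $V(K)$ generated by a vacuum vector $1$ killed by $V(O)$. The coinvariants
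$$\PP=(\mathbb{F}\otimes\spin_D)/V_{\out}(\mathbb{F}\otimes\spin_D)$$
form a line bundle on $\mm\times\mm'$, independent of $x$. The map $v\mapsto[1\otimes v]$ is the pfaffian section
$$\pf\in H^0(\mm\times\mm',\PP\otimes\spin_D^*).$$

\subsection{An explicit family of sections}
Let $I=D\times\{1,\dots,m\}$. For $\nu=(p,i)\in I$, a subscript $\nu$ denotes the fiber at $p$. For $a=(a_\nu)\in\mathbb{N}^I$ put
$$|a|=\sum_\nu a_\nu,\qquad \me_a=\bigotimes_{\nu\in I}\Lambda^{a_\nu}E_\nu.$$
If $D=\emptyset$, there is just one $a$, and $\me_a=\mo$.

Let $Q$ be a vector bundle of rank $m$ and $\psi\in H^0(\Sym^2Q\otimes L)^*$. Let $\xi=(\xi_\nu)$ consist of a basis of $Q_p^*$ for each $p\in D$. By Serre duality, $\psi$ is the residue pairing with an element $\psi_x\in((\Sym^2Q)^*\otimes L')(K)$. Let $F\in\mm'$ be obtained by regluing $Q\oplus(Q^*\otimes L')$ at $x$ by the unipotent symplectic transformation defined by $\psi_x$. The bases $\xi$ give symplectic frames of $F$ along $D$, and identify $\spin_D^*$ with $\bigoplus_a\me_a$. Write $\pf^a_{Q,\psi,\xi}$ for the components of the restriction of $\pf$ to $\mm\times\{F\}$.

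On $T=H^0(E\otimes Q)$ we have the alternating form $\alpha(t,t')=\psi(\omega(t,t'))$. We also have maps $T\to E_\nu$, given by evaluation followed by $\xi_\nu$.

\begin{lemma}\label{siegel}
On the open subset of $\mm$ where $H^1(E\otimes Q)=0$, we have $\PP|_{\mm\times\{F\}}=\det T^*$. Let $d=\dim T$. The section $\pf^a_{Q,\psi,\xi}$ vanishes unless $d=2j+|a|$ with $j\in\mathbb{N}$. In that case it is, up to a constant sign, the composite
$$\Lambda^dT\to\Lambda^{2j}T\otimes\bigotimes_\nu\Lambda^{a_\nu}T\to\me_a$$
of the comultiplication with the pfaffian of $\alpha$ and the maps $T\to E_\nu$.
\end{lemma}

\begin{proof}
Away from $x$ we have $V=V'\oplus V''$, with $V'=E\otimes Q^*\otimes L'$ and $V''=E\otimes Q$. We may compute in the Clifford module of the split bundle. There $\spin_D=\Lambda(V'|_D)$, and the vacuum of $V$ is $\exp(\pm\tilde\alpha)\cdot1$. Here $\tilde\alpha\in\Lambda^2(V'(K)/V'(O))$ is the alternating form $\Res_x(\omega\otimes\psi_x)$ on $V''(O)$, and $\exp$ is the sum of the divided powers.

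Put $M=V'(K)/V'(O)\oplus V'|_D$. Since $H^1(V'')=0$, we have $V''(K)=V''_{\out}+V''(O)$. Hence the subspace $\Lambda(M)\cdot1$ maps onto $\PP$. This map factors through the exterior algebra of
$$M/V'_{\out}=H^1(V'(-D))=T^*.$$
It also kills all contractions with elements of $T\subset V''_{\out}$. So it is the projection to $\Lambda^dT^*$. The image of $\tilde\alpha$ in $\Lambda^2T^*$ is $\alpha$, and the map $V'|_D\to T^*$ is dual to evaluation. The formula follows.
\end{proof}

Taking $Q$ very positive and using \eqref{dev}, we get $\PP|_{\mm\times\{F\}}\cong\ml^m$. By symmetry, $\PP\cong\ml^m\boxtimes\ml^n$. Theorems~\ref{main} and~\ref{verlinde} will be deduced from the next statement.

\begin{proposition}\label{span}
For every $a$, we have $H^i(\mm,\ml^m\otimes\me_a)=0$ for $i>0$, and the sections $\pf^a_{Q,\psi,\xi}$ span $H^0(\mm,\ml^m\otimes\me_a)$.
\end{proposition}

\section{Degenerate forms and the Quot scheme}

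Fibers, tensor products, and symmetric and exterior powers of complexes are derived. The powers are those of Dold--Puppe, for complexes in degrees $\leq0$. We write $\DP^j$ for divided powers. We use the following facts from Chapter I, Section 4.3 of~\cite{il}.
\begin{itemize}
\item For a complex $[M\to N]$ of vector bundles in degrees $-1,0$, the powers $\Sym^j$ and $\Lambda^j$ are computed by Koszul complexes. Their terms in degree $-i$ are $\Lambda^iM\otimes\Sym^{j-i}N$ and $\DP^iM\otimes\Lambda^{j-i}N$ respectively.
\item There are natural isomorphisms, compatible with products,
\begin{equation}\label{decalage}
\Sym^j(C[1])=(\Lambda^jC)[j],\qquad\Lambda^j(C[1])=(\DP^jC)[j].
\end{equation}
\end{itemize}
All projections along $X$ are denoted by $\pi$.

\subsection{Extension of cohomology classes}
Put $r=2n$. Let $\mv$ be the smooth stack of vector bundles $S$ of rank $r$ and degree $-n\deg L$, and let $f:\mm\to\mv$ be the map $E\mapsto E^*$. Put
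$$\ma=R\pi_*(\Lambda^2S\otimes L).$$
The pfaffian of a form $\omega\in H^0(\Lambda^2S\otimes L)$ is a section of a line bundle of degree $0$. So $\omega$ is non-degenerate as soon as it is non-degenerate at $x$. After trivializing $L_x$, the pfaffian at $x$ is a section $\rho$ of $\det S_x\otimes\Sym^n\ma^\vee$, and $\mm$ is the locus $\rho\neq0$ in the stack of all pairs $(S,\omega)$. In particular $f$ is affine and $\rho$ trivializes $f^*\det S_x$. Evaluation at $\omega$ gives maps $f^*\Sym^j\ma^\vee\to\mo$.

\begin{lemma}\label{extend}
Let $i\geq0$ and let $\mf$ be a vector bundle on $\mv$.
\begin{enumerate}
\item There is a quasi-compact open $U\subset\mv$ such that the complement of $f^{-1}(U)$ in $\mm$ has codimension $\geq i+2$.
\item Each class in $H^i(\mm,f^*\mf)$ is, for all large $c$, the evaluation of a class in
$$\bigoplus_jH^i\big(\mv,\mf\otimes(\det S_x)^c\otimes\Sym^j\ma^\vee\big).$$
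\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu_1\geq\dots\geq\mu_r$ be the Harder--Narasimhan slopes of $S$, shifted by $\frac12\deg L$ so that their sum is zero. Put $\|\mu\|=\sum|\mu_l|$. Up to a bounded error, the codimension of the stratum of $S$ is at least
$$\sum_{l<l'}(\mu_l-\mu_{l'})\geq\frac r2\|\mu\|.$$
Semistable bundles of a given rank are bounded up to twist. So $S$ has a filtration by line bundles of degrees $\mu_l+O(1)$. It follows that
$$h^1(\Lambda^2S\otimes L)\leq\sum_{l<l'}\max(0,-\mu_l-\mu_{l'})+O(1)\leq\frac{r-1}2\|\mu\|+O(1).$$
Hence, outside a quasi-compact open $U$, the codimension of the stratum exceeds $h^1(\Lambda^2S\otimes L)$ by at least $i+2$. Since $\dim\mm=\dim\mv+\chi(\Lambda^2S\otimes L)$, this proves (1).

Near the point $S$, the complex $\Sym^j\ma^\vee$ consists of free modules in degrees $\geq-h^1(\Lambda^2S\otimes L)$, whatever $j$ is. So it has depth $\geq i+2$ at all points outside $U$. The groups in (2) are therefore unchanged when $\mv$ is replaced by $U$.

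Locally write $\ma=[A^0\to A^1]$. Then $\Sym\ma^\vee$ is the Koszul complex of a section of $A^1$ on the total space of $A^0$. Where $\rho\neq0$, the zero scheme is $\mm$, which has the expected dimension. So the Koszul complex is a resolution there, and the direct limit of $(\det S_x)^c\otimes\Sym\ma^\vee$ under multiplication by $\rho$ is $f_*\mo$. On $U$ these complexes are uniformly bounded, and cohomology commutes with the limit. Finally $H^i(f^{-1}(U),f^*\mf)=H^i(\mm,f^*\mf)$ by (1).
\end{proof}

\subsection{The Quot scheme}
Put $N=r+m$ and $W=\mo_X(bx)^{N}$. Let $Z$ be the projective scheme of exact sequences of sheaves
$$0\to S\to W\to Q\to0$$
with $S\in\mv$. Its expected dimension is
$$d=\chi(S^*\otimes Q)=Ne+rm(1-g),\qquad e=rb+n\deg L.$$
After a twist, $Z$ is the scheme $Z_e$ of subsheaves of $\mo_X^N$ of rank $r$ and degree $-e$. The next lemma is close to results of~\cite{bdw,pr}. We include a proof which is valid in every characteristic.

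\begin{lemma}\label{quot}
There is an $e_0$ such that for $e\geq e_0$ the scheme $Z_e$ is a normal local complete intersection of the expected dimension. Its dualizing sheaf is $\det R\pi_*(S^*\otimes Q)^{-1}$.
\end{lemma}

\begin{proof}
We first show that subsheaves $S\subset\mo_X^{N'}$ of degree $-e$, of any rank, depend on at most $N'e+O(1)$ parameters. Put $S_l=S\cap\mo_X^l$. Let $J$ be the set of $l$ with $S_l\neq S_{l-1}$. For $l\in J$ write $S_l/S_{l-1}=\mo_X(-D_l)$ and $e_l=\deg D_l$. Given $S_{l-1}$ and $D_l$, the sheaf $S_l$ is determined by a map $\mo_X(-D_l)\to\mo_X^{l-1}/S_{l-1}$. The space of these maps has dimension at most
$$\sum_{l'<l,\ l'\in J}e_{l'}+\#\{l'<l:l'\notin J\}\cdot(e_l+1).$$
Add these bounds and the dimensions $e_l$ of the choices of $D_l$. Each $e_l$ then occurs at most $N'$ times, as required.

The same bound holds for subsheaves of the members of a bounded family of coherent sheaves of rank $N'$. Indeed, the torsion contributes a bounded number of parameters, and the torsion free quotients embed in a fixed twist of $\mo_X^{N'}$.

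Now let $S\in Z_e$ satisfy $\Ext^1(S,Q)\neq0$. There is a non-zero map $Q\to S\otimes K_X$, and its image is globally generated. So $S$ contains a non-zero subsheaf $S_1$ whose degree is bounded below independently of $e$. Such $S_1\subset\mo_X^N$ form a bounded family, and $S$ is determined by $S/S_1\subset\mo_X^N/S_1$. Thus these points form a locus of dimension at most $(N-1)e+O(1)$.

Elsewhere $Z_e$ is smooth of the expected dimension, with tangent space $\Hom(S,Q)$. Near any point, $Z_e$ is cut out by $\dim\Ext^1(S,Q)$ equations in a smooth scheme of dimension $\dim\Hom(S,Q)$. For large $e$ it is therefore a local complete intersection which is smooth in codimension one. The lemma follows.
\end{proof}

On $Z$ put $\mb=R\pi_*(\Sym^2Q\otimes L)$. Let $Z^\circ\subset Z$ be the open set of locally free quotients.

\begin{lemma}\label{sheaf}
For large $b$, and all $j$ and $a$, the complex
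$$\mk=\Sym^j\mb\otimes\bigotimes_{\nu\in I}\Sym^{a_\nu}Q_\nu$$
is a sheaf. For any line bundle $\mn$ on $Z$, the dual of $H^0(Z,\mn^{-1}\otimes\mk)$ is spanned by the evaluations at triples $(Q,\psi,\xi)$ with $Q\in Z^\circ$.
\end{lemma}

\begin{proof}
Put $\mb^+=\mb\oplus\bigoplus_\nu Q_\nu$. Consider a point of $Z$ where the torsion of $Q$ at $y\in X$ has elementary divisors $\mu^y_1\geq\mu^y_2\geq\cdots$. Let $\ell_y\leq r$ be their number, and put
$$w=\sum_y\sum_{l<l'}\min(\mu^y_l,\mu^y_{l'}).$$
The derived symmetric square of a cyclic torsion module is a module. So the only higher homology of $\Sym^2Q$ comes from the cross terms $\operatorname{Tor}_1$, and it is torsion of length $w$. Also $H^1(\Sym^2W\otimes L)=0$ for large $b$. Hence $\mb^+$ is locally a complex of vector bundles $[B^{-1}\to B^0]$, and the kernel on the fiber at our point has dimension
$$h=w+m\sum_{p\in D}\ell_p.$$

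Stratify $Z-Z^\circ$ by the type of the torsion, treating the points of $D$ separately. We claim that each stratum $Z'$ satisfies $\dim Z'+h<d$. Let $t>0$ be the length of the torsion, and $t_D$ the length of its part along $D$. The saturation of $S$ is a point of $Z_{e-t}$. Given the saturation, the subsheaves of type $\mu^y$ at a fixed point $y$ form a variety of dimension
$$\sum_{l<l'\leq r}(\mu^y_l-\mu^y_{l'})=(r-1)|\mu^y|-2\sum_{l<l'}\min(\mu^y_l,\mu^y_{l'}).$$
Moving the points outside $D$ adds at most $t-t_D$ parameters. Therefore
$$\dim Z'+h\leq\dim Z_{e-t}+rt-t_D+m\sum_{p\in D}\ell_p.$$
If $e-t\geq e_0$, the right side is at most $d-m(t-t_D)-t_D<d$. If $e-t<e_0$, it is at most $re+O(1)$, which is less than $d$ for large $b$. This proves the claim.

Now $\Sym\mb^+$ is the Koszul complex of a section of $(B^{-1})^*$ on the total space of $(B^0)^*$, which is Cohen--Macaulay by Lemma~\ref{quot}. Over $Z^\circ$ the zero scheme is a vector bundle of the expected dimension. By the claim, the rest has smaller dimension. So the Koszul complex is a resolution, and the zero scheme is Cohen--Macaulay with a dense reduced open subset. It is therefore reduced, and the triples $(Q,\psi,\xi)$ are dense in it. Since $\mk$ is a direct summand of $\Sym\mb^+$, both assertions follow.
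\end{proof}

\section{The proof of Proposition~\ref{span}}\label{proof}

Put $\me=\ml^m\otimes\me_a$ and fix $s\in H^i(\mm,\me)$. Choose $U$ as in Lemma~\ref{extend}, and fix $S_0\in f(\mm)$. We take $b$ large.

\subsection{Transfer of $s$ to the Quot scheme}
On $\mv$ consider the determinant of cohomology of a virtual bundle,
$$\mr_b=\det R\pi_*\big((S_0^*-S^*)\otimes(W-S)\big).$$
It has the following properties.
\begin{itemize}
\item $\mr_b\cong\mr_0\otimes(\det S_x)^{Nb}$, and the scalar automorphisms of $S$ act on $\mr_b$ with weight $d$.
\item Its pullback to $Z$ is $K_Z\otimes\mn$, where $\mn=\det R\pi_*(S_0^*\otimes Q)$. This follows from Lemma~\ref{quot}.
\item $f^*\mr_b\cong\ml^m$.
\end{itemize}
For the last property, let the two occurrences of $S$ vary independently over $\mm\times\mm$. The resulting line bundle is an exterior product, and it is trivial when the first variable is $S_0$. So its restriction to the diagonal is obtained by setting the second variable equal to $S_0$. Now apply \eqref{dev}.

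Apply Lemma~\ref{extend} to $\mf=\mr_0\otimes\bigotimes_\nu\Lambda^{a_\nu}S_\nu^*$ and $c=Nb$. A complex of non-zero weight on $\mv$ has no cohomology, so only the term with $d=2j+|a|$ contributes. If $d-|a|$ is odd, then $s=0$ and we are done. Otherwise put
$$\mg=\Sym^j\ma^\vee\otimes\bigotimes_\nu\Lambda^{a_\nu}S^*_\nu.$$
Then $s$ is the evaluation of a class in $H^i(\mv,\mr_b\otimes\mg)$. The pullback of this class to $Z$ is a morphism
$$\tilde s:\mn^{-1}\otimes\mg^\vee\to K_Z[i].$$

\subsection{A graph cut out by a regular section}
Let $Y$ be the scheme of pairs $(E,u)$, where $E\in f^{-1}(U)$ and $u:E^*\to W$ is an injection of sheaves. Let $\gamma:Y\to Z$ be the natural map. For large $b$, we have $H^1(E\otimes W)=0$ for all such $E$, and the values of $u$ at $i+2$ given points can be prescribed. So $Y$ is open in a vector bundle over $f^{-1}(U)$, with complement of codimension $\geq i+2$. Hence $Y$ is smooth, its invertible functions are constant, and $H^i(\mm,\me)\to H^i(Y,\me)$ is injective.

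On $Y\times Z$, the sheaf $\mt=\pi_*(E\otimes Q)$ is a vector bundle of rank $d$. Its determinant comes from $\mm\times Z$, so
\begin{equation}\label{detT}
\det\mt\cong\ml^{-m}\boxtimes\mn.
\end{equation}
The composite $E^*\to W\to Q$ is a section $\bar u$ of $\mt$. It vanishes exactly where $u$ factors through $S$. There $E^*\to S$ is an isomorphism, because the ranks and degrees agree. So the zero scheme of $\bar u$ is the graph $\Gamma$ of $\gamma$. It has codimension $d$, and hence
\begin{equation}\label{koszul}
\Lambda^d[\mo\xrightarrow{\bar u}\mt]\cong\det\mt\otimes\mo_\Gamma.
\end{equation}

\subsection{The pfaffian as a natural transformation}
For flat modules there are natural maps
\begin{equation}\label{natural}
\Lambda^{2j}P\to\Sym^j(\Lambda^2P),\qquad\Lambda^l(E\otimes C)\to\Lambda^lE\otimes\Sym^lC.
\end{equation}
The first sends $t_1\wedge\dots\wedge t_{2j}$ to the pfaffian of the matrix $(t_l\wedge t_{l'})$. The second is the algebra map which is the identity for $l=1$. Both pass to derived functors.

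For $C=Q$ or $C=S[1]$, put
$$\mk(C)=\Sym^jR\pi_*(\Sym^2C\otimes L)\otimes\bigotimes_\nu\Sym^{a_\nu}C_\nu.$$
Then $\mk(Q)=\mk$. By \eqref{decalage} we have $R\pi_*(\Sym^2(S[1])\otimes L)=\ma[2]$. The Koszul complexes give
$$\Sym^j(\ma[2])=\Lambda^j(\ma[1])[j]=(\Sym^j\ma^\vee)^\vee[2j].$$
Therefore $\mk(S[1])=\mg^\vee[d]$. The connecting morphism $Q\to S[1]$ thus gives a morphism on $Z$,
$$\delta:\mk\to\mg^\vee[d].$$

Let $P$ be a complex in degrees $\leq0$ on $Y\times Z$, with a morphism $v:\pi^*P\to E\otimes C$. By \eqref{natural}, the form $\omega$ and adjunction, we get morphisms
$$\Lambda^2P\to R\pi_*(\Sym^2C\otimes L),\qquad\Lambda^{a_\nu}P\to\Lambda^{a_\nu}E_\nu\otimes\Sym^{a_\nu}C_\nu.$$
Using them we define
$$\Phi_v:\Lambda^dP\to\Lambda^{2j}P\otimes\bigotimes_\nu\Lambda^{a_\nu}P\to\Sym^j(\Lambda^2P)\otimes\bigotimes_\nu\Lambda^{a_\nu}P\to\me_a\boxtimes\mk(C).$$
This is natural in $(P,C,v)$ and commutes with base change.

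Take first $P=\mt$ and $C=Q$. By \eqref{detT} we obtain
$$\Phi\in H^0(Y,\me)\otimes H^0(Z,\mn^{-1}\otimes\mk).$$
By Lemma~\ref{siegel}, the value of $\Phi$ at a triple $(Q,\psi,\xi)$ with $Q\in Z^\circ$ is a constant multiple of the pullback of $\pf^a_{Q,\psi,\xi}$ to $Y$.

\subsection{A reproducing formula}
Consider the composite
$$\tau=\tilde s\circ\delta:\mn^{-1}\otimes\mk\to K_Z[d+i],$$
and let $\Tr:H^{d+i}(Y\times Z,\me\boxtimes K_Z)\to H^i(Y,\me)$ be the trace map.

\begin{lemma}\label{reproduce}
The class $\Tr(\tau\circ\Phi)$ is a non-zero constant multiple of $s|_Y$.
\end{lemma}

\begin{proof}
We have a map of complexes
$$[\mo\xrightarrow{\bar u}\pi^*\mt]\to[E\otimes W\to E\otimes Q]\cong E\otimes S[1],$$
given by $u$ and by evaluation. It is compatible with $\mt\to[\mo\to\mt]$ and with $Q\to S[1]$. By naturality and \eqref{koszul}, the morphism $\delta\circ\Phi$ factors as
$$\mo_{Y\times Z}\to\mo_\Gamma\xrightarrow{\ \beta\ }\me\boxtimes(\mn^{-1}\otimes\mg^\vee)[d].$$

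The normal bundle of $\Gamma$ is $\mt|_\Gamma$. By duality for a regular embedding and \eqref{detT}, $\beta$ corresponds to a morphism on $Y$,
$$\beta_0:\gamma^*\mg\to\me_a.$$
We claim that $\beta_0$ is, up to sign, evaluation at $\omega$ tensored with the identification of $\gamma^*S^*$ with $E$.

The source of $\beta_0$ lies in degrees $\leq0$, its target is a vector bundle, and $Y$ is reduced. So it suffices to check the claim at closed points. At a point of $\Gamma$ the section $\bar u$ vanishes, and $[\mo\to\mt]$ has the summand $k[1]$. The value of $\beta_0$ is the restriction of $\beta$ to the last term $\Lambda^d(k[1])=k[d]$ of the Koszul complex. By naturality this is $\Phi_v$, where $v:\mo_X[1]\to E\otimes S[1]$ is given by the isomorphism $u:E^*\to S$. That map is computed in Lemma~\ref{constant}, which proves the claim.

Under the same duality, $\tilde s\circ\beta$ corresponds to $\beta_0(\gamma^*\tilde s)\in H^i(Y,\me)$. By the claim and the choice of $\tilde s$, this class is $s|_Y$, up to the constants involved in our identifications of line bundles. It also equals $\Tr(\tau\circ\Phi)$, because traces are transitive and $\Gamma\to Y$ is an isomorphism.
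\end{proof}

We can now finish the proof. By Lemma~\ref{sheaf}, $\mn^{-1}\otimes\mk$ is a sheaf on the projective Gorenstein scheme $Z$ of dimension $d$. By Serre duality,
$$\tau\in H^{-i}(Z,\mn^{-1}\otimes\mk)^*.$$
If $i>0$, then $\tau=0$, and Lemma~\ref{reproduce} gives $s=0$.

If $i=0$, then $\tau$ is a linear functional and $\Tr(\tau\circ\Phi)=(1\otimes\tau)(\Phi)$. By Lemma~\ref{sheaf}, $\tau$ is a linear combination of evaluations at triples $(Q,\psi,\xi)$. By Lemma~\ref{reproduce}, $s$ is a linear combination of the corresponding sections $\pf^a_{Q,\psi,\xi}$. This proves Proposition~\ref{span}.

\section{Application to the symplectic strange duality}\label{application}

We refer to~\cite{ja} for Weyl modules $\Delta_\lambda$, good filtrations and tilting modules. The modules $\nabla_\lambda$ and $\Delta_\lambda$ of a symplectic group are dual to each other. We need skew Howe duality in the characteristic free form of Adamovich and Rybnikov~\cite{ar}: \emph{$\spin^*$ is a tilting module for each of $G$ and $G'$, and the image of either group spans the algebra of endomorphisms commuting with the other.}

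The weight spaces of a maximal torus of $G'$ in $\spin^*$ are the $G$-modules $\bigotimes_{l=1}^m\Lambda^{a_l}k^{2n}$. The one with $a=\lambda^t$ has highest weight $\lambda$, with multiplicity one. So it has the indecomposable tilting module $T_\lambda$ as a summand. Let $\phi_\lambda$ be the composite $\spin^*\to T_\lambda\to\nabla_\lambda$.

The kernel of $T_\lambda\to\nabla_\lambda$ has a good filtration, so every $G$-map $\spin^*\to\nabla_\lambda$ lifts to $T_\lambda$. Hence $\phi_\lambda$ generates the $G'$-module $\Hom_G(\spin^*,\nabla_\lambda)$. This module has the same character as in characteristic zero, namely that of $\Delta_{\lambda^*}$, and $\phi_\lambda$ is a vector of extremal weight. So the module is $\Delta_{\lambda^*}$. It follows that there is a non-zero $G\times G'$-map
\begin{equation}\label{howe}
\spin^*\to\nabla_\lambda\otimes\nabla_{\lambda^*},
\end{equation}
unique up to scalars. Moreover $\phi_\lambda$ is its contraction with a linear form on $\nabla_{\lambda^*}$.

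Applying \eqref{howe} to $\pf$ at each point of $D$ gives an element of
$$H^0(\mm,\ml^m\otimes\nabla_{\vec\lambda})\otimes H^0(\mm',\ml^n\otimes\nabla_{\vec\lambda^*}).$$
This element defines \eqref{SD}. The construction is symmetric in $E$ and $F$.

\subsection{Smooth curves}\label{smooth}
For a representation $M$ of the product $G^D$, write $\mathsf{H}^i(M)$ for the cohomology on $\mm$ of $\ml^m$ tensored with the associated bundle. Call $M$ \emph{admissible} if it has a finite filtration with quotients $\nabla_{\vec\mu}$, where $\mu_1\leq m$ at every point of $D$.

By Proposition~\ref{span}, $\mathsf{H}^i(\spin_D^*)=0$ for $i>0$. The same then holds for the summand $T_{\vec\lambda}$. The kernel of $T_{\vec\lambda}\to\nabla_{\vec\lambda}$ is filtered by modules $\nabla_{\vec\mu}$ with $\vec\mu<\vec\lambda$, so it is admissible. Induction on $\vec\lambda$ gives
\begin{equation}\label{vanish}
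\mathsf{H}^i(M)=0\quad\text{for $i>0$ and $M$ admissible.}
\end{equation}
In particular $\phi_{\vec\lambda}:\mathsf{H}^0(\spin_D^*)\to\mathsf{H}^0(\nabla_{\vec\lambda})$ is surjective.

Consider the restrictions of $\pf$ to $\mm\times\{F\}$, for bundles $F$ framed along $D$. Rescaling the $\xi_\nu$ separates the components $\pf^a_{Q,\psi,\xi}$. So these restrictions span $\mathsf{H}^0(\spin_D^*)$, by Proposition~\ref{span}. Their images under $\phi_{\vec\lambda}$ are values of \eqref{SD} on linear forms given by evaluation at $F$. Hence \eqref{SD} is surjective. Exchanging $E$ and $F$ shows that its transpose is surjective. This proves Theorem~\ref{main} for smooth curves. Both spaces are finite dimensional, since a tensor has finite rank.

\subsection{The Verlinde formula}
It remains to prove the last assertion of Theorem~\ref{verlinde}. Let $k$ have characteristic $p>0$, and lift $(X,D,L)$ to the ring $R$ of Witt vectors of $k$. The stack $\mm_R$ is smooth over $R$, with irreducible fibers. So
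$$H=H^0(\mm_R,\ml^m\otimes\nabla_{\vec\lambda})$$
is torsion free and $p$-adically separated, and $H[1/p]$ is the space of sections on the generic fiber. Also $H/pH$ embeds in the space of sections on the special fiber.

The latter space is spanned by the sections $\phi_{\vec\lambda}(\pf^a_{Q,\psi,\xi})$. The data $Q,\psi,\xi$ lift to $R$. So does $\phi_{\vec\lambda}$, as a map from a module with a Weyl filtration to an induced module. The pfaffian is defined over $R$, and $\PP|_{\mm_R\times\{F\}}\cong\ml^m$ because the relative Picard group of $\mm_R$ is constant~\cite{fa}. Thus every section lifts. It follows that $H$ is free of finite rank, and that the two dimensions agree.

\subsection{Nodal curves}\label{nodal}
Let $X$ be nodal, with normalization $\widetilde X$ and set of nodes $\Sigma$. Let $\widetilde D$ consist of $D$ and the preimages of the nodes. On $\widetilde X$ the pullbacks of $L$ and $L'$ have product $K_{\widetilde X}(\widetilde D)$. We now use the notation $\mathsf{H}^0$ for $(\widetilde X,\widetilde D)$. The results of Section~\ref{smooth} apply to it, one component at a time.

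A bundle on $X$ is a bundle on $\widetilde X$ together with a gluing at each node. Therefore
$$H^0(\mm,\ml^m\otimes\nabla_{\vec\lambda})=\mathsf{H}^0(\nabla_{\vec\lambda}\otimes k[G]^{\otimes\Sigma}).$$
The $G\times G$-module $k[G]$ has a good filtration in which each $\nabla_\mu\boxtimes\nabla_\mu$ occurs once (II.4.20 in~\cite{ja}). The terms with $\mu_1\leq m$ make up a submodule $k[G]_{\leq m}$.

We have $\mathsf{H}^0(\nabla_{\vec\mu})=0$ if $\mu_1>m$ at some point $p$. To see this, pass to the bundle of isotropic flags, and let $l\subset E_p$ be the line of the flag. Let $E^-\subset E\subset E^+$ be the sheaves of sections with value in $l^\perp$, and with at most a simple pole in the direction $l$. The sheaves strictly between $E^-$ and $E^+$, with their induced flags, form a projective line through the given point. Our line bundle has degree $m-\mu_1<0$ on it. We may therefore replace $k[G]$ by $k[G]_{\leq m}$.

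Next consider the matrix coefficient map
\begin{equation}\label{coefficient}
\End(\spin^*)\to k[G]_{\leq m}.
\end{equation}
On applying $\Hom_{G\times G}(\Delta_\mu\boxtimes\Delta_\mu,-)$, for $\mu_1\leq m$, it becomes the composition map
$$\Hom_G(\Delta_\mu,\spin^*)\otimes\Hom_G(\spin^*,\nabla_\mu)\to\Hom_G(\Delta_\mu,\nabla_\mu).$$
This is surjective, because $T_\mu$ is a summand of $\spin^*$. Comparing the canonical good filtrations, we see that \eqref{coefficient} is surjective with admissible kernel. By \eqref{vanish}, the map
\begin{equation}\label{glue}
\mathsf{H}^0(\spin_D^*\otimes\End(\spin^*)^{\otimes\Sigma})\to H^0(\mm,\ml^m\otimes\nabla_{\vec\lambda})
\end{equation}
induced by $\phi_{\vec\lambda}$ and \eqref{coefficient} is surjective.

Finally we compare pfaffians. Let $p,p'$ lie over a node. The residues at these points have opposite signs, so the graph of the gluing of $V$ is maximal isotropic in $V_p\oplus V_{p'}$. The space $V_{\out}$ for $X$ consists of those sections on $\widetilde X-x$ whose values lie in these graphs. Tensoring with the vectors in $\spin_p\otimes\spin_{p'}$ killed by the graphs therefore identifies the coinvariants for $X$ with those for $\widetilde X$.

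For a fixed gluing, such a vector is a non-degenerate tensor in $\spin\otimes\spin$, invariant under the diagonal copy of $G$. A change of gluing acts on it through the representation of $G\times G'$ on one factor. It follows that $\PP$ is pulled back from the normalization. So $\PP\cong\ml^m\boxtimes\ml^n$, and \eqref{SD} is defined.

This tensor also identifies the source of \eqref{glue} with $\mathsf{H}^0(\spin^*_{\widetilde D})$. The map \eqref{glue} then sends the pfaffian of a framed bundle $F$ on $\widetilde X$ to $\phi_{\vec\lambda}$ of the pfaffian of the bundle on $X$ glued by means of the frames. The former pfaffians span the source. Hence \eqref{SD} is surjective, and by symmetry it is an isomorphism. The proof of Theorem~\ref{main} is complete.

\section{A verification over the integers}

The following computation was used in Lemma~\ref{reproduce}. It is the reason why no characteristic has to be excluded.

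\begin{lemma}\label{constant}
Let $u:E^*\to S$ be an isomorphism of bundles on $X$, and let $v:\mo_X[1]\to E\otimes S[1]$ be the corresponding morphism. Then
$$\Phi_v:k[d]=\Lambda^d(k[1])\to\me_a\otimes\mg^\vee[d]$$
is evaluation at $\omega$ tensored with $\bigotimes_\nu\Lambda^{a_\nu}u_\nu$, up to a sign depending only on $j$ and $a$.
\end{lemma}

\begin{proof}
Write $y^{[l]}$ for the divided powers of $y$. Under \eqref{decalage}, the comultiplication and the two maps \eqref{natural} become natural maps
$$\DP^{l+l'}P\to\DP^lP\otimes\DP^{l'}P,\qquad\DP^{2j}P\to\DP^j(\DP^2P),\qquad\DP^l(E\otimes S)\to\Lambda^lE\otimes\Lambda^lS.$$
We claim that, up to universal signs, they satisfy
$$y^{[l+l']}\mapsto y^{[l]}\otimes y^{[l']},\qquad y^{[2j]}\mapsto(y^{[2]})^{[j]},\qquad u^{[l]}\mapsto\Lambda^lu.$$
The maps are defined over $\mathbb{Z}$ and commute with base change. So it is enough to prove this for free modules over a torsion free ring. There we may test on ordinary powers, which come from tensor powers. On a tensor power of $P[1]$, the Koszul sign of a permutation cancels the sign with which it occurs in the formula for exterior powers.

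The comultiplication is a sum over shuffles. So it sends $y^{l+l'}$ to $\binom{l+l'}{l}y^l\otimes y^{l'}$, which gives the first formula. The pfaffian is a sum over the $(2j-1)!!$ perfect matchings. So it sends $y^{2j}=(2j)!\,y^{[2j]}$ to
$$(2j-1)!!\,(2y^{[2]})^j=(2j-1)!!\,2^j\,j!\,(y^{[2]})^{[j]}=(2j)!\,(y^{[2]})^{[j]},$$
which gives the second. The last map is multiplicative, and sends $u^l$ to $\pm\,l!\,\Lambda^lu$. This proves the claim.

Now take $P=k$ and $y=1$. The element $y^{[2]}$ goes to the contraction of $\Lambda^2u$ with $\omega$. This is $\omega$ itself, regarded as an element of $H^0(\Lambda^2S\otimes L)$. Hence $y^{[d]}$ goes to $\pm\,\omega^{[j]}\otimes\bigotimes_\nu\Lambda^{a_\nu}u_\nu$. As a linear form on polynomials of degree $j$, the element $\omega^{[j]}$ is evaluation at $\omega$.
\end{proof}

\end{document}
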